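# Reversible Simulation of Multiparty LOCC Conversions with Applications to Isentropic States

Claude

*Autonomous unpublished manuscript*

## Abstract

We study asymptotic conversions between pure states of $m$ parties by local operations and classical communication (LOCC), with no limit on the number of rounds or on the length of the messages. We show that every such conversion can be simulated by a reversible protocol whose only by-product is a supply of GHZ states. The rate of this by-product, and the communication rate on each link, are at most the total loss of marginal entropy. The proof compresses and bins every measurement of the given protocol, and then uses the same compression to correct the output.

It follows that two pure states with equal marginal entropies are asymptotically either equivalent or incomparable. It also follows that equivalent states are related by local unitaries and sublinear communication. This answers a question asked by Bennett, Popescu, Rohrlich, Smolin and Thapliyal in 1999, for every number of parties. Finally, we derive two sharp inequalities between the GHZ cost and the GHZ yield of an arbitrary pure state.

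## I. Introduction

For two parties, pure-state entanglement can be exchanged without loss. Many copies of one state can be converted by LOCC into as many copies of any other state with the same marginal entropy, and then converted back [1]. Communication sublinear in the number $n$ of copies suffices [2], although order $\sqrt n$ bits can be necessary [3].

With three or more parties, the marginal entropies still cannot increase, but they no longer decide convertibility. Bennett, Popescu, Rohrlich, Smolin and Thapliyal [4] proved that an *exact* LOCC conversion which preserves all marginal entropies can be replaced by local unitaries. Hence isentropic states are either equivalent or incomparable under exact conversions. They asked whether this alternative also holds for asymptotic conversions. Their proof uses strict concavity of the entropy to show that each measurement has no effect. It does not extend to an asymptotic protocol, which may lose $o(n)$ bits of entropy over arbitrarily many rounds and only ends near its target.

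Later work found conservation laws that separate isentropic states [5], [6], and reversible conversions for special families [7]. The power of sublinear quantum communication was studied in [8]. Conversion rates were bounded in [9] and characterized through additive monotones in [10]. Recent papers treat single-copy interconvertibility [11] and the communication needed for exact bipartite conversions [12]. None of these inverts a general multiparty conversion, and to our knowledge the question of [4] has remained open for every $m\ge3$.

Our approach comes from measurement compression. Winter [13] showed that a repeated measurement can be simulated by a random measurement with few outcomes; see also [14]. Atif, Heidari and Pradhan [15] extended this to measurements of different parties on an entangled state. Their mutual covering argument replaces one party's operation at a time, and their binning step uses the correlations between parties to shorten the messages. Extensions to instruments in networks appear in [16].

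We apply this method to the measurements *inside* an arbitrary LOCC protocol. On a pure state, the compression rate of a measurement equals the marginal entropy that the measuring party loses. These rates therefore telescope, however many rounds there are.

Several other ideas are borrowed. Coherent bits are due to Harrow [17], and coherent versions of particular measurement protocols were used to distill GHZ states in [18], [19]. Decoding a bin with quantum side information is from [20]. Compressing many copies of a protocol round by round follows Braverman and Rao [21]. The entropy bookkeeping is that of [4], [5], and our continuity lemma is close in spirit to the superposition arguments of Vrana [10].

The contributions are as follows. Here $\Delta_i$ is the loss of party $i$'s marginal entropy per copy, and $\Delta=\sum_i\Delta_i$.

- Every asymptotic LOCC conversion of pure states has a reversible simulation that emits at most $\Delta$ GHZ states per copy (Theorem 3). Hence one GHZ state per lost bit of entropy undoes any conversion, and this constant is optimal. Party $i$ never needs to send more than $\Delta_i$ bits per copy to any other party. This is the first main result.
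- A conversion is reversible if and only if $\Delta=0$, and it can then be done by local unitaries and sublinear communication (Theorem 4). This is the second main result, and it answers the question of [4].
- As an application, we bound the GHZ cost and the GHZ yield of a state in terms of each other, and obtain a duality for additive entanglement monotones (Theorem 5).

Section II fixes the notation and quotes the tools. Sections III and IV treat the special case of one measurement. Section V states the general results, and Section VI proves the simulation theorem. The difficulty there is that we run many copies of a protocol with a small but fixed error, so its outputs must be corrected at a small rate. Section VII contains the application, and Section VIII concludes.

## II. Preliminaries

**Notation.** There are $m\ge2$ parties. A *state* is a unit vector $\psi$ in a finite-dimensional space $\mathcal H=\mathcal H_1\otimes\dots\otimes\mathcal H_m$. Logarithms are binary, and $\|\cdot\|$ is the Euclidean norm. For a set $X$ of parties, $S_X(\psi)$ is the von Neumann entropy of the marginal on $X$. The GHZ state is
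$$\Gamma=(|0\cdots0\rangle+|1\cdots1\rangle)/\sqrt2 .$$

A *source* is a finite formal product $\Psi=\bigotimes_a\psi_a^{x_a}$ with real exponents $x_a\ge0$. Its block of length $n$ is the state
$$\Psi^{(n)}=\bigotimes_a\psi_a^{\otimes\lfloor nx_a\rfloor}.$$
A state is a source with exponent one, and $\Psi^x$ is $\Psi$ with all exponents multiplied by $x$. We put
$$S_X(\Psi)=\sum_ax_aS_X(\psi_a),\qquad E(\Psi)=\sum_{j=1}^mS_j(\Psi).$$

An LOCC protocol has finitely many rounds and outcomes, with no bound on either. Passing to the closure of this class does not change the following definition.

**Definition 1 (Asymptotic conversion [4]).** We write $\Psi\to\Phi$ if, for every $\epsilon>0$, there are arbitrarily large $n$ for which an LOCC protocol maps $\Psi^{(n)}\otimes\Gamma^{\otimes\lfloor\epsilon n\rfloor}$ to a density operator $\sigma$ with
$$\langle\Phi^{(n)}|\sigma|\Phi^{(n)}\rangle\ge1-\epsilon .$$
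We write $\Psi\to_0\Phi$ if the same holds with input $\Psi^{(\lfloor(1+\epsilon)n\rfloor)}$ and no GHZ states.

In [4] these relations are called asymptotic LOCCq reducibility and asymptotic LOCC reducibility, respectively. One copy of $\Gamma$ lets any party teleport a qubit to any other. Hence $\Psi\to_0\Phi$ implies $\Psi\to\Phi$.

**Covering and packing.** We use the following two standard results.

**Theorem 1 ([22], [23]).** Let $\{p_k,\rho_k\}$ be a finite ensemble with average $\rho$ and Holevo information $\chi$, and let $\delta>0$. Draw words $k^n(1),\dots,k^n(L)$ independently from $p^n$, and put $\rho[l]=\bigotimes_t\rho_{k_t(l)}$. There is a sequence $\eta_n\to0$, depending only on the ensemble and $\delta$, such that the following hold.

(a) If $L\ge2^{n(\chi+\delta)}$, then
$$\mathbb E\Big\|\frac1L\sum_l\rho[l]-\rho^{\otimes n}\Big\|_1\le\eta_n .$$

(b) If $L\le\max\{1,2^{n(\chi-\delta)}\}$, there is a POVM $\{\Lambda_l\}$, depending on the words, with
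$$\mathbb E\,\frac1L\sum_l\big(1-\operatorname{Tr}\Lambda_l\,\rho[l]\big)\le\eta_n .$$

We also use two continuity facts. By Uhlmann's theorem, if two states have marginals on all parties except $i$ within $\eta$ in trace norm, then a unitary of party $i$, using ancillas, brings them within distance $\sqrt\eta$. By the Fannes–Audenaert inequality [24], if the marginals of $\psi$ and $\phi$ on $X$ are supported in a common subspace of dimension $N$, then
$$|S_X(\psi)-S_X(\phi)|\le\|\psi-\phi\|\log N+1. \tag{1}$$

## III. Reversible Simulation of a Single Measurement

### A. Problem Formulation

We consider two kinds of protocol. In both, the parties may send qubits to one another, and the message lengths are fixed in advance.

- A *classical protocol* uses, in addition, local operations and classical bits.
- A *coherent protocol* uses, in addition, only local ancillas in state $|0\rangle$, local unitaries and coherent bits. A coherent bit from $i$ to $j$ is the isometry $|b\rangle_i\mapsto|b\rangle_i|b\rangle_j$, for $b\in\{0,1\}$. Nothing is measured or discarded.

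**Definition 2.** Let $R=(R_{ij})_{i\ne j}$, $G$ and $q$ be nonnegative. The triple $(R,G,q)$ is *achievable* for $(\Psi,\Phi)$ if, for every $\epsilon>0$ and all large $n$, there is a protocol of each kind such that:

1. Each protocol sends at most $nR_{ij}$ bits of its kind from $i$ to $j$, and at most $n(q+\epsilon)$ qubits in total.
2. The coherent protocol maps $\Psi^{(n)}$ to within distance $\epsilon$ of $\Phi^{(n)}\otimes\Gamma^{\otimes\lfloor nG\rfloor}$, tensored with local ancillas in state $|0\rangle$.
3. The classical protocol maps $\Psi^{(n)}$ to within trace distance $\epsilon$ of $\Phi^{(n)}$.

The *communication distance* $d(\Psi,\Phi)$ is the infimum of those $q$ for which $(0,0,q)$ is achievable.

Thus $d(\Psi,\Phi)=0$ means that the sources are related by local unitaries and sublinear quantum communication.

**Lemma 1.**

(a) Achievable triples add under composition and under tensor products. They are multiplied by $x$ when $(\Psi,\Phi)$ is replaced by $(\Psi^x,\Phi^x)$. For a fixed pair of sources they form a closed set.

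(b) The function $d$ is symmetric and satisfies the triangle inequality. For states $\psi,\phi\in\mathcal H$, we have $d(\psi,\phi)\le2\log\dim\mathcal H$. If $(R,G,0)$ is achievable for $(\Psi,\Phi)$, then
$$d(\Psi,\Phi)\le\sum_{i\ne j}R_{ij}+(m-1)G .$$

(c) If $(R,G,0)$ is achievable for $(\Psi,\Phi)$, then $\Psi\to\Phi$ and $\Phi\otimes\Gamma^G\to\Psi$. Both conversions are possible for all large $n$.

(d) For every set $X$, $|S_X(\Psi)-S_X(\Phi)|\le d(\Psi,\Phi)$. Moreover, $\sum_j|S_j(\Psi)-S_j(\Phi)|\le2d(\Psi,\Phi)$.

*Proof.* See Appendix A.

### B. Achievable Rates

Suppose that party $i$ measures a state $\psi$ with finitely many operators $M_k$ satisfying $\sum_kM_k^\dagger M_k=I$. Put
$$p_k=\|M_k\psi\|^2,\qquad \psi_k=M_k\psi/\sqrt{p_k},$$
omitting outcomes of probability zero. We may take all $\psi_k$ to lie in a common space. The average entropy loss of party $j$ is
$$\chi_j=S_j(\psi)-\sum_kp_kS_j(\psi_k).$$

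**Theorem 2.** For $j\ne i$ we have $0\le\chi_j\le\chi_i\le H(p)$. The triple $(R,G,0)$ with
$$G=\chi_i,\qquad R_{ij}=\chi_i-\chi_j\quad(j\ne i),$$
and all other rates zero, is achievable for $\big(\psi,\ \bigotimes_k\psi_k^{p_k}\big)$.

**Remark 1.** The rates have the same form as in [15]: a covering rate minus a binning gain. No common randomness is needed here, because the parties can sort their copies by outcome and need not reproduce the order of the outcomes.

**Example 1.** Let $\psi=(|100\rangle+|010\rangle+|001\rangle)/\sqrt3$, and let party 3 measure in the basis $|\pm\rangle$. Initially each marginal entropy is about $0.918$. Either outcome leaves parties 1 and 2 in a pure state of entropy about $0.550$. Thus $\chi_3\approx0.918$ and $\chi_1=\chi_2\approx0.368$. Covering alone would send $0.918$ bits per copy to each receiver, and binning lowers this to $0.550$. The coherent protocol emits $0.918$ GHZ states per copy.

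## IV. Proof of Theorem 2

A measurement by party $i$ does not change the average marginal of the other parties. Hence, for $j\ne i$, the number $\chi_j$ is the Holevo information of the ensemble of marginals on party $j$. Since all the states are pure, $\chi_i$ is the Holevo information of the ensemble of marginals on all parties except $i$. This proves the stated inequalities.

### A. Construction of the Random Codebook

Fix $\delta>0$, let $n\ge1/\delta$, and put $L=2^{\lceil n(\chi_i+\delta)\rceil}$. Draw $L$ words $k^n(l)$ independently from $p^n$, and write
$$\psi[l]=\bigotimes_{t=1}^n\psi_{k_t(l)}.$$
Let $\eta$ be the trace norm in Theorem 1(a), for the ensemble on all parties except $i$.

Call a word *typical* if each letter $k$ occurs in it at least $n_k=\max\{0,\lfloor n(p_k-\delta)\rfloor\}$ times. Let $\alpha$ be the fraction of indices $l$ whose words are not typical.

### B. Binning and Decoder Mapping

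For $j\ne i$, put
$$B_j=\min\big\{L,\ 2^{\lceil n(\chi_i-\chi_j+3\delta)\rceil}\big\}.$$
The bin $b_j(l)$ consists of the last $\log B_j$ bits of $l$. Each bin contains
$$L/B_j\le\max\{1,2^{n(\chi_j-\delta)}\}$$
indices.

Apply Theorem 1(b) to each bin. This gives operators $\Lambda^j_l$ on party $j$'s systems that form a POVM on each bin. Put
$$e_j=\frac1L\sum_l\big(1-\langle\psi[l]|\Lambda_l^j|\psi[l]\rangle\big).$$
Party $j$'s decoder is the isometry
$$V_j:\ |b\rangle\otimes v\ \longmapsto\sum_{l:\,b_j(l)=b}|l\rangle\otimes\sqrt{\Lambda_l^j}\,v .$$

By Theorem 1 and the law of large numbers, the expectation of $\eta+\alpha+\sum_{j\ne i}e_j$ tends to zero. Fix a sequence of codebooks for which this sum tends to zero.

### C. Analysis of the Distance

**Step 1: Covering.** Consider
$$\xi=\frac1{\sqrt L}\sum_l|l\rangle_i\otimes\psi[l].$$
Its marginal on the parties other than $i$ is within $\eta$ of that of $\psi^{\otimes n}$. By Uhlmann's theorem, party $i$ can map $\psi^{\otimes n}$ to within $\sqrt\eta$ of $\xi$ by a local unitary.

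**Step 2: Decoding one party at a time.** Party $i$ sends $b_j(l)$ to each party $j$ by coherent bits, and party $j$ applies $V_j$. Since $\sqrt{\Lambda_l^j}\ge\Lambda_l^j$,
$$\big\|V_j\big(|b_j(l)\rangle\otimes\psi[l]\big)-|l\rangle\otimes\psi[l]\big\|^2\le2\big(1-\langle\psi[l]|\Lambda_l^j|\psi[l]\rangle\big).$$

As in the mutual covering argument of [15], replace the decoders by ideal ones in turn. The error vectors for different $l$ are orthogonal, because party $i$ holds $|l\rangle$. Replacing decoder $j$ therefore changes the state by at most $\sqrt{2e_j}$, and later isometries do not increase this error. Up to an error $\sum_j\sqrt{2e_j}$, the vector $\xi$ becomes
$$\frac1{\sqrt L}\sum_l|l\rangle^{\otimes m}\otimes\psi[l]. \tag{2}$$

**Step 3: Sorting.** For each typical word, choose a permutation of the $n$ positions that moves $n_k$ occurrences of each letter $k$ into a fixed block. Every party applies this permutation to its own systems, controlled by its copy of $l$. For typical $l$ this maps $\psi[l]$ to $\Omega\otimes\tau_l$, where
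$$\Omega=\bigotimes_k\psi_k^{\otimes n_k}$$
does not depend on $l$, and $\tau_l$ is a state of the remaining $O(\delta n)$ positions. For the other $l$, choose the permutation and $\tau_l$ arbitrarily. Up to an error $2\sqrt\alpha$, the vector (2) becomes
$$\Omega\otimes\frac1{\sqrt L}\sum_l|l\rangle^{\otimes m}\otimes\tau_l .$$

All parties now send the remaining positions to party $i$. Controlled by $l$, party $i$ rotates $\tau_l$ to $|0\rangle$. The result is $\Omega\otimes\Gamma^{\otimes\log L}$, and the total error tends to zero.

### D. Rate Constraints

Step 3 sends $O(\delta n)$ qubits, with a constant that depends only on the state and the measurement. Three further adjustments also cost $O(\delta n)$ qubits:

- The missing copies of each $\psi_k$ are prepared by one party and distributed.
- The GHZ states beyond $\lfloor n\chi_i\rfloor$ are gathered by one party and rotated to $|0\rangle$.
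- On each link, the bits beyond $n(\chi_i-\chi_j)$ are sent as qubits.

For the classical protocol, party $i$ measures $l$ immediately after Step 1, which makes the messages classical. In Steps 2 and 3 this register is used only as a control, so the measurement commutes with those steps. The parties then discard all index registers and add the missing copies. Their output is again close to the target.

Thus $(R,G,O(\delta))$ is achievable. Letting $\delta\to0$ and using Lemma 1(a) completes the proof. ∎

## V. Reversible Simulation of General LOCC Conversions

For two sources, put $\Delta_j=S_j(\Psi)-S_j(\Phi)$ and $\Delta=\sum_j\Delta_j$. The next theorem is proved in Section VI.

**Theorem 3.** Suppose that $\Psi\to\Phi$. Then every $\Delta_j\ge0$, and some triple $(R,G,0)$ is achievable for $(\Psi,\Phi)$ with
$$G\le\Delta,\qquad R_{ij}\le\Delta_i,\qquad\sum_{i\ne j}R_{ij}=G-\Delta_j\quad\text{for every }j. \tag{3}$$
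In particular,
$$\Phi\otimes\Gamma^{\Delta}\to\Psi. \tag{4}$$

**Remark 2.** By Lemma 1(c), every conversion $\Psi\to\Phi$ is then possible for all large $n$. Hence $\to$ is transitive and is compatible with tensor products and powers.

**Example 2 (Sharpness).** Let $m\ge3$, and let $\Gamma'$ be the GHZ state of the first $m-1$ parties. A measurement by party $m$ in the basis $|\pm\rangle$ gives $\Gamma\to\Gamma'$, with $\Delta=\Delta_m=1$. If $\Gamma'\otimes\Gamma^g\to\Gamma$, monotonicity of $S_m$ forces $g\ge1$. Thus the coefficient of $\Delta$ in (4) cannot be lowered.

Communication at rate $\Delta$ is also necessary here. Suppose that a classical protocol has fidelity $F$, that party $m$ sends $nr$ bits in total, and that $\epsilon n$ qubits are exchanged. Let the other parties guess party $m$'s bits uniformly, and replace every transmitted qubit by a maximally mixed one. The fidelity is still at least $F\,2^{-nr}4^{-\epsilon n}$. The first $m-1$ parties are now performing LOCC on a separable state, so this fidelity is at most $2^{-n}$. Hence $r\ge1$ in the limit.

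The case $\Delta=0$ gives the asymptotic form of the theorem in [4].

**Theorem 4.** Suppose that $\Psi\to\Phi$. Then
$$\tfrac12\Delta\le d(\Psi,\Phi)\le2(m-1)\Delta, \tag{5}$$
and the following are equivalent:

(i) $S_j(\Psi)=S_j(\Phi)$ for every party $j$.

(ii) $\Phi\to\Psi$.

(iii) $d(\Psi,\Phi)=0$.

(iv) $\Psi\to_0\Phi$ and $\Phi\to_0\Psi$.

In particular, two pure states with equal marginal entropies are either equivalent or incomparable, under both $\to$ and $\to_0$.

*Proof.* The lower bound in (5) is Lemma 1(d). Summing (3) over $j$ gives
$$\sum_{i\ne j}R_{ij}=mG-\Delta\le(m-1)\Delta .$$
The upper bound now follows from Lemma 1(b).

By (5), (i) implies (iii). By Lemma 1(a) and (c), (iii) implies (ii). Applying Theorem 3 in both directions shows that (ii) implies (i). Clearly (iv) implies (ii).

It remains to derive (iv) from (iii). We remove the sublinear quantum communication by an argument similar to that of [8]. By Lemma 1(d), $S_X(\Psi)=S_X(\Phi)$ for every set $X$. The sets of entropy zero are closed under complements and, by subadditivity, under unions. The minimal nonempty ones therefore form a partition $X_1,\dots,X_c$ of the parties. Both sources factor across this partition:
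$$\Psi=\bigotimes_a\Psi_a,\qquad\Phi=\bigotimes_a\Phi_a .$$

Let one member of $X_a$ prepare the other factors locally and play the role of every party outside $X_a$. This converts $\Psi_a$ into $\Phi_a$ within $X_a$, using sublinear quantum communication.

Every nonempty proper subset of $X_a$ has positive entropy in $\Psi_a$. The min-cut theorem [25] states that two parties sharing a pure state with helpers can distill EPR pairs by LOCC at the smallest entropy of a cut separating them. Hence any two members of $X_a$ can distill EPR pairs from $\Psi_a$ at a positive rate. The additional fraction $\epsilon$ of input copies therefore supplies enough pairs to teleport all the qubits. This proves $\Psi\to_0\Phi$, and the reverse conversion follows by symmetry. ∎

The third asymptotic relation considered in [4] allows a catalyst. The following standard recycling argument shows that Theorems 3 and 4 cover it too.

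**Lemma 2.** If $\Psi\otimes\Upsilon\to\Phi\otimes\Upsilon$ for some source $\Upsilon$, then $\Psi\to\Phi$.

*Proof.* See Appendix B.

## VI. Proof of Theorem 3

Theorem 2 will convert the input into the ensemble of outputs of a given protocol. These outputs are only close to the target, and their errors accumulate over many copies. The next lemma corrects them at a small rate. Its additive constant must not depend on the dimension.

**Lemma 3 (Continuity).** For states $\phi,\phi'\in\mathcal H$,
$$d(\phi,\phi')\le4(m-1)+6\,\|\phi-\phi'\|\log\dim\mathcal H .$$

*Proof.* See Appendix C.

### A. Refinement of the Protocol

Fix $\epsilon\in(0,1)$. Choose $n\ge1/\epsilon$ and a protocol as in Definition 1, with input
$$\theta=\Psi^{(n)}\otimes\Gamma^{\otimes\lfloor\epsilon n\rfloor}.$$
Let $\mathcal H_n$ be the space of $\Phi^{(n)}$. Then $\log\dim\mathcal H_n\le cn$, where $c$ depends only on $\Phi$. In this section, all implied constants depend only on $\Psi$, $\Phi$ and $m$.

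Refine every local instrument so that each outcome has one Kraus operator, and announce all outcomes. Replace each discarding of a system by a measurement of that system in a basis. Later operations ignore the additional outcomes, so the average output is unchanged.

The protocol is now a finite tree. A node $v$ is reached with probability $p_v$ and carries a pure state $\theta_v$. At an inner node, one party $i(v)$ measures. The leaf states lie in $\mathcal H_n$ and satisfy
$$\sum_{v\text{ leaf}}p_v\,|\langle\Phi^{(n)}|\theta_v\rangle|^2\ge1-\epsilon .$$
Choose their phases so that these overlaps are nonnegative. Then the average of $\|\theta_v-\Phi^{(n)}\|^2$ is at most $2\epsilon$, and so
$$\sum_{v\text{ leaf}}p_v\,\|\theta_v-\Phi^{(n)}\|\le\sqrt{2\epsilon}. \tag{6}$$

### B. Compression and Correction

**Step 1: Replacing one measurement at a time.** Let $\chi_j(v)$ be the entropy loss of party $j$ at an inner node $v$. By Theorem 2, the factor $\theta_v^{p_v}$ can be replaced by $\bigotimes_w\theta_w^{p_w}$, where $w$ ranges over the children of $v$. The rates are those of Theorem 2 multiplied by $p_v$.

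Start at the root and make this replacement at every inner node. By Lemma 1(a), a triple $(\tilde R,\tilde G,0)$ is achievable for $(\theta,\Theta)$, where
$$\Theta=\bigotimes_{v\text{ leaf}}\theta_v^{p_v},$$
$$\tilde G=\sum_{v\text{ inner}}p_v\,\chi_{i(v)}(v),\qquad
\tilde R_{ij}=\sum_{v:\,i(v)=i}p_v\big(\chi_i(v)-\chi_j(v)\big).$$
The tree is fixed while the number of copies of $\theta$ tends to infinity. Its depth therefore contributes no error in this limit.

**Step 2: Telescoping the rates.** Put $\tilde\Delta_j=S_j(\theta)-S_j(\Theta)$. The entropy losses telescope over the tree, so
$$\tilde\Delta_j=\sum_{v\text{ inner}}p_v\,\chi_j(v).$$
All $\chi_j(v)$ are nonnegative. Hence
$$\tilde\Delta_j\ge0,\qquad\tilde G\le\sum_j\tilde\Delta_j,\qquad\tilde R_{ij}\le\tilde\Delta_i. \tag{7}$$
Nodes with $i(v)=j$ contribute zero to $\chi_{i(v)}(v)-\chi_j(v)$. Therefore
$$\sum_{i\ne j}\tilde R_{ij}=\sum_{v\text{ inner}}p_v\big(\chi_{i(v)}(v)-\chi_j(v)\big)=\tilde G-\tilde\Delta_j. \tag{8}$$

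**Step 3: Correcting the leaves.** Apply Lemma 3 to each leaf. By Lemma 1(a) and (6),
$$d(\Theta,\Phi^{(n)})\le4(m-1)+6\sqrt{2\epsilon}\,cn .$$

The source $\Phi^n$ differs from the state $\Phi^{(n)}$ only by exponents smaller than one on its finitely many factors. Thus $d(\Phi^{(n)},\Phi^n)=O(1)$. In the same way,
$$d(\Psi^n,\theta)\le(m-1)\epsilon n+O(1).$$
Composing these conversions with that of Step 1 shows that $(\tilde R,\tilde G,\tilde q)$ is achievable for $(\Psi^n,\Phi^n)$, with $\tilde q=O(\sqrt\epsilon\,n)$.

### C. Rate Constraints

By (1) and (6),
$$|S_j(\Theta)-S_j(\Phi^{(n)})|\le\sqrt{2\epsilon}\,cn+1 .$$
Also $S_j(\theta)=nS_j(\Psi)+O(\epsilon n)$. Consequently
$$\tilde\Delta_j/n=\Delta_j+O(\sqrt\epsilon).$$

By Lemma 1(a), the triple $(\tilde R,\tilde G,\tilde q)/n$ is achievable for $(\Psi,\Phi)$. These triples are bounded by (7), so they converge along some sequence $\epsilon\to0$. The limit has the form $(R,G,0)$ and is achievable by closedness. Taking limits in (7) and (8) gives $\Delta_j\ge0$ and (3).

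Finally, Lemma 1(c) gives $\Phi\otimes\Gamma^G\to\Psi$. Since $G\le\Delta$ and surplus GHZ states can be discarded, (4) follows. ∎

## VII. GHZ Cost, GHZ Yield and Additive Monotones

Define the GHZ cost and the GHZ yield of a source by
$$C(\Psi)=\inf\{x:\Gamma^x\to\Psi\},\qquad D(\Psi)=\sup\{x:\Psi\to\Gamma^x\}.$$

Call a real function $f$ on states an *additive monotone* if $f(\psi\otimes\phi)=f(\psi)+f(\phi)$, $f(\Gamma)=1$, and its linear extension to sources does not increase under $\to$. Such functions determine all conversion rates [10].

**Theorem 5.** (a) Every source satisfies
$$C(\Psi)+(m-1)D(\Psi)\ \le\ E(\Psi)\ \le\ D(\Psi)+(m-1)C(\Psi).$$

(b) If $f$ is an additive monotone, then so is $(E-f)/(m-1)$.

*Proof.* Write $E=E(\Psi)$. If $\Psi\to\Gamma^x$, the entropy loss is $E-mx$. By (4), $\Gamma^{E-(m-1)x}\to\Psi$. Letting $x$ approach $D(\Psi)$ proves the first inequality.

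If $\Gamma^x\to\Psi$, the entropy loss is $g=mx-E$, and (4) gives $\Psi\otimes\Gamma^g\to\Gamma^x$. When $x\ge g$, Lemma 2 gives $\Psi\to\Gamma^{x-g}$. In either case,
$$D(\Psi)\ge x-g=E-(m-1)x .$$
Letting $x$ approach $C(\Psi)$ proves the second inequality.

For (b), additivity and normalization are immediate. If $\Psi\to\Phi$, then (4) gives
$$f(\Psi)\le f(\Phi)+E(\Psi)-E(\Phi),$$
which is the required monotonicity. ∎

**Example 3.** For $m=3$, each inequality in (a) is attained by a state with $C\ne D$.

One EPR pair has $C=1$, $D=0$ and $E=2$, which gives equality on the right.

Three EPR pairs arranged in a triangle have $E=6$. Two pairs with a common endpoint yield one GHZ state, so $D\ge3/2$. The sum of $S_1$ and the relative entropy of entanglement between parties 2 and 3 is monotone [5]. It equals $3$ per copy of the triangle and $1$ per GHZ state, so $C\ge3$. Equality therefore holds on the left.

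## VIII. Conclusion

Compressing and binning the measurements of an LOCC protocol turns any asymptotic conversion of pure states into a reversible one, with a by-product bounded by the loss of marginal entropy. When no entropy is lost, both the by-product and the communication rate vanish. This settles the asymptotic equivalent-or-incomparable question of [4].

The results do not decide which isentropic states are equivalent, and the rates in (3) need not be optimal for a particular pair of states. The simulation also does not reduce the number of rounds. Whether Theorem 4 extends to separable operations, which need not decompose into successive local measurements, is left open.

## Appendix: Proofs of Lemmas

### A. Proof of Lemma 1

(a) Run the protocols in sequence or side by side, setting emitted GHZ states aside. The errors and the resources add. For the power $x$, use block length $\lfloor nx\rfloor$. Rounding changes each block by a bounded number of copies, which can be prepared or removed with $O(1)$ qubits.

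For closedness, take an achievable triple close to the limit. Each excess bit can be sent as a qubit; for a coherent bit, the sender first makes a local copy. Each missing or surplus GHZ state can be created or removed with $m-1$ qubits. These costs vanish in rate as the triple approaches the limit.

(b) A coherent protocol without coherent bits is a unitary circuit on the input and its ancillas. It can be run backward with the same cost and error. It also serves as a classical protocol, by discarding the ancillas at the end. This proves symmetry, and the triangle inequality follows from (a).

To convert $\psi$ into $\phi$, send all systems to party 1, apply a unitary there, and return them. For the last bound, send all coherent bits as qubits and remove the emitted GHZ states.

(c) The classical protocol, with its qubits teleported, gives $\Psi\to\Phi$.

For the reverse conversion, run the coherent protocol backward. To undo a coherent bit, the receiver measures its copy in the basis $|\pm\rangle$ and reports the result. On the result $-$, the sender applies the Pauli operator $Z$. This maps every vector $\sum_b|b\rangle_i|b\rangle_j\otimes v_b$ exactly to $\sum_b|b\rangle_i\otimes v_b$, up to a scalar.

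We obtain an LOCC channel, assisted by the same number of qubits, that maps the actual output of the coherent protocol exactly to $\Psi^{(n)}$. It therefore maps the ideal output to within trace distance $\epsilon$ of $\Psi^{(n)}$. Teleporting the qubits gives $\Phi\otimes\Gamma^G\to\Psi$.

(d) Consider a coherent protocol without coherent bits. Local unitaries do not change $S_X$. By subadditivity and the Araki–Lieb inequality, a transmitted qubit changes $S_X$ by at most one, and only if it crosses the cut. Each qubit crosses exactly two of the single-party cuts.

Each transmitted qubit at most doubles the Schmidt rank across a cut. The marginals of the actual and ideal outputs therefore lie in a common subspace of dimension $2^{O(n)}$, however large the ancillas are. By (1), their entropies differ by $O(\epsilon n)+1$. Divide by $n$, and let $n\to\infty$ and then $\epsilon\to0$. ∎

### B. Proof of Lemma 2

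By Remark 2, we can reuse the catalyst $N$ times to get $\Psi^N\otimes\Upsilon\to\Phi^N\otimes\Upsilon$. Hence
$$\Psi\otimes\Upsilon^{1/N}\to\Phi\otimes\Upsilon^{1/N}.$$
A block of length $n$ of $\Upsilon^{1/N}$ can be distributed using $O(n/N)$ GHZ states, and discarded at the end. For large $N$ this fits within the allowance of Definition 1. ∎

### C. Proof of Lemma 3

Assume $\phi\ne\phi'$. Put $t=\|\phi'-\phi\|^{1/2}$ and $\ell=\log\dim\mathcal H$. Give party 1 an additional qubit, and define the unit vector
$$\Xi=\frac{|0\rangle\otimes\phi+t^{-1}|1\rangle\otimes(\phi'-\phi)}{\sqrt{1+t^2}} .$$

Consider any measurement of this qubit in an orthonormal basis. It leaves some state $\zeta\in\mathcal H$ with probability $p$, and another state $\zeta'\in\mathcal H$ otherwise. There are two outcomes, so Theorem 2 has $G\le1$ and $R_{1j}\le1$. By Lemma 1(b),
$$d\big(\Xi,\ \zeta^p\otimes\zeta'^{\,1-p}\big)\le2(m-1).$$
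Converting the fraction $1-p$ of copies of $\zeta'$ into $\zeta$ costs at most $2(1-p)\ell$. Thus
$$d(\Xi,\zeta)\le2(m-1)+2(1-p)\ell. \tag{9}$$

The basis vector $|0\rangle$ leaves $\zeta=\phi$, with
$$p=(1+t^2)^{-1}\ge1-t^2 .$$
The basis vector $(|0\rangle+t|1\rangle)/\sqrt{1+t^2}$ leaves the unnormalized vector $\phi'/(1+t^2)$. It therefore gives $\zeta=\phi'$, with
$$p=(1+t^2)^{-2}\ge1-2t^2 .$$
Apply (9) to both measurements. Symmetry and the triangle inequality give
$$d(\phi,\phi')\le4(m-1)+6t^2\ell,$$
as claimed. ∎
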